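\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\QFS}{QFS}
\DeclareMathOperator{\err}{err}
\newcommand{\NC}{\mathsf{NC}^1}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{openProb}{Open Problem}

\title{Simulations and Separations between Boolean Formulas, Quantum Formulas, and Two-Way Quantum Finite Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum formula, as defined by Yao in 1993, is a quantum circuit in the shape of a tree. Each wire carries only one qubit, but that qubit can be in any of a continuum of states, and it has remained open whether quantum formulas can be superpolynomially smaller than Boolean formulas.

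We prove that they cannot. Every bounded-error quantum formula, and more generally every bounded-error quantum circuit of constant treewidth, has an equivalent Boolean formula of polynomial size. Quantum formulas do have a smaller advantage: every $n$-bit function has one of size $O(2^n/n)$, which is optimal, whereas almost all functions need Boolean formulas of size $\Omega(2^n/\log n)$. We also show that making a read-once quantum circuit classical, while keeping it read-once, costs exactly one exponential in the treewidth. Finally, we extend the simulation to computations with feedback: two-way finite automata with quantum and classical states that run in expected polynomial time recognize only languages in nonuniform $\NC$.
\end{abstract}

\section{Introduction}

Proving that general quantum circuits are, or are not, more powerful than classical circuits is far beyond current methods. One can hope for definite answers when quantum information must pass through narrow bottlenecks. The most basic circuit model of this kind is the \emph{quantum formula} of Yao \cite{Yao}, in which each gate passes a single qubit on to the rest of the computation. A natural generalization, studied by Markov and Shi \cite{MS} and by de Oliveira Oliveira \cite{dOO}, allows any circuit whose graph has constant treewidth.

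Yao showed that majority has no quantum formulas of linear size, and Roychowdhury and Vatan \cite{RV} proved an explicit lower bound of $\Omega(n^2/\log^2 n)$; see also Klauck \cite{Klauck}. In the other direction, Roychowdhury and Vatan simulated a quantum formula of size $s$ and depth $d$ by a Boolean \emph{circuit} of nearly linear size and depth $O(d\log\log s)$. Balancing the formula and applying Jung's evaluation of arithmetic formulas \cite{Jung} gives a Boolean \emph{formula} of size $s^{O(\log^* s)}$, the best published bound that we know how to derive. Polynomial simulations were known in special cases. Cosentino, Kothari, and Paetznick \cite{CKP} treated read-once formulas, and Ablayev et al.\ \cite{AGKMP} treated \emph{syntactic} branching programs of bounded width, which must have bounded error even when different readings of a variable disagree.

The general question remained. Can quantum formulas be polynomially simulated by classical formulas? De Oliveira Oliveira \cite{dOO} records this as a longstanding open problem and asks three more questions. Can quantum circuits of treewidth $t$ be polynomially simulated by circuits of treewidth $t-1$? Can they be polynomially simulated by quantum formulas? Can read-once quantum circuits of treewidth $t$ be polynomially simulated by read-once classical circuits of treewidth $t$?

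We answer all four questions. The first theorem settles the first three of them. (The \emph{arity} of a circuit is the largest number of wires at a gate, and its \emph{gap} is the least distance between an acceptance probability and the threshold.)

\begin{theorem}\label{thm:main}
Suppose that $f$ is computed with gap $\gamma$ by a quantum circuit of size $s$, treewidth $t\geq 1$, and arity $r$. Then $f$ has a Boolean circuit of depth $O(rt\log s+\log(1/\gamma))$, and hence a Boolean formula of size $s^{O(rt)}\gamma^{-O(1)}$.
\end{theorem}

Write $\FS(f)$ and $\QFS(f)$ for the Boolean and the bounded-error quantum formula size of $f$. Boolean formulas are special quantum formulas, so we obtain the following.

\begin{corollary}\label{cor:main}
$\FS(f)\leq \QFS(f)^{O(1)}$ for every $f$. For each fixed $t\geq1$, bounded-error quantum circuits of polynomial size, constant arity, and treewidth at most $t$ compute exactly nonuniform $\NC$.
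\end{corollary}

Our starting point is the method by which Remscrim \cite{Rem}, building on Dwork and Stockmeyer \cite{DS}, proved time lower bounds for two-way finite automata with quantum and classical states (2QCFA). He summarizes one side of a cut by a \emph{transfer operator}, a quantum channel of constant dimension. Channels are contractions, so parts with nearby transfer operators are interchangeable, and a volume bound shows that $O(\log(1/\epsilon))$ bits specify a transfer operator to within $\epsilon$. We attach transfer operators to sets of gates. In a read-once circuit, constant precision suffices, and his argument leads to the answer to the fourth question.

\begin{theorem}\label{thm:readonce}
Fix the arity $r\geq4$. For each constant $t$, bounded-error read-once quantum circuits of treewidth $t$ can be polynomially simulated by read-once Boolean circuits of treewidth $2^{O(t)}$. In general, treewidth $2^{\Omega(t)}$ is necessary, at any size.
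\end{theorem}

When variables are read many times, errors add up over the gates, and a transfer operator must be specified by $\Theta(\log s)$ bits. This logarithm reflects real power. We show that a quantum formula can store that many bits per gate and retrieve them with bounded error. The result is, to our knowledge, the first asymptotic separation between the two formula sizes when all gates of bounded arity are allowed.

\begin{theorem}\label{thm:sep}
Every $f:\{0,1\}^n\to\{0,1\}$ has $\QFS(f)=O(2^n/n)$. For all but a $o(1)$ fraction of these functions, $\QFS(f)=\Theta(2^n/n)$, while $\FS(f)=\Omega(2^n/\log n)$.
\end{theorem}

To prove Theorem~\ref{thm:main}, we never wait for all the bits of a transfer operator. We produce them one at a time, most significant first, and the next level starts work after a constant delay. This is the principle of \emph{on-line arithmetic}, due to Trivedi and Ercegovac \cite{TE} and based on the signed digits of Avizienis \cite{Avi}. Overlapping depth with precision also underlies the work of Cheng and Wang \cite{CW} on circuits of unbounded fan-in; see also \cite{CHW}.

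Lastly, we return to 2QCFA. Remscrim showed that the languages they recognize in expected polynomial time lie in $\mathsf{L/poly}$. On-line arithmetic alone does not improve this, because the head can cross a cut many times, and this feedback can magnify errors polynomially at every level of a recursion. We overcome the difficulty with a second pipeline, which runs over the condition number.

\begin{theorem}\label{thm:twoway}
If a 2QCFA recognizes a language with bounded error in expected time $T(n)$, then the language has Boolean circuits of depth $O(\log (nT(n)))$. In particular, if $T$ is a polynomial, the language is in nonuniform $\NC$.
\end{theorem}

The last assertion is optimal, since some regular languages are complete for $\NC$ \cite{Bar}.

Section~\ref{sec:prelim} defines the models. Section~\ref{sec:transfer} develops transfer operators for circuits and proves Theorem~\ref{thm:readonce}. Theorems~\ref{thm:main}, \ref{thm:sep}, and \ref{thm:twoway} are proved in Sections~\ref{sec:sim}, \ref{sec:sep}, and \ref{sec:twoway}, respectively. Section~\ref{sec:disc} lists some open problems.

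\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum Computation}

An \emph{operation} is a completely positive linear map, from the operators on one register to those on another, that does not increase the trace of any positive operator. It is a \emph{channel} if it preserves the trace. A register may have no qubits, in which case its operators are scalars. Let $\|\cdot\|_1$ denote the trace norm and $\|\cdot\|$ the Euclidean or operator norm. If $\Phi$ is an operation and $B$ is Hermitian, then splitting $B$ into its positive and negative parts gives
\begin{equation}\label{eq:contract}
\|\Phi(B)\|_1\leq\|B\|_1 .
\end{equation}

Let $\mathcal P=\{I,X,Y,Z\}$ be the set of Pauli matrices. We identify $P\in\mathcal P^b$ with the corresponding tensor product. The operators $P/2^b$ have trace norm $1$ and form a basis of the operators on $b$ qubits. The coefficient of $P/2^b$ in an operator $B$ is $\Tr(PB)$.

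\subsection{Definition of the Models}

A \emph{quantum circuit} is a directed acyclic multigraph whose edges are qubits. Each vertex applies an operation from its incoming edges to its outgoing edges. A vertex labeled by a variable $x_i$ has no incoming edge and prepares $|x_i\rangle$ on its one outgoing edge. A single output vertex applies $\rho\mapsto\langle1|\rho|1\rangle$ to one qubit. Every other vertex applies an arbitrary channel that does not depend on $x$; this includes preparing and discarding qubits. The composition of all these operations is a number $\acc(x)$, the acceptance probability.

The circuit computes $f$ with \emph{gap} $\gamma$ if, for some $\theta$, we have $\acc(x)\geq\theta+\gamma$ when $f(x)=1$ and $\acc(x)\leq\theta-\gamma$ when $f(x)=0$. \emph{Bounded error} means $\theta=1/2$ and $\gamma=1/6$. The \emph{size} is the number of vertices, the \emph{arity} is the maximum degree, and the \emph{treewidth} is that of the underlying undirected graph.

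A \emph{quantum formula} is a circuit whose graph is a tree directed toward the output. Up to constant factors in size and arity, this is equivalent to Yao's definition by unitary gates \cite[Section 3]{RV}. The measure $\QFS$ refers to any fixed arity $r\geq3$.

Boolean circuits are nonuniform and may use every gate of fan-in at most two. A circuit of depth $d$ unfolds into a formula of size $O(2^d)$. Any function of $p$ bits has depth $O(p)$; we call this a \emph{table lookup}. A quantum or Boolean circuit is \emph{read-once} if no variable labels two of its vertices.

A 2QCFA \cite{AW,Rem} has finitely many classical states, a quantum register of constant dimension, and a two-way head on an input enclosed by end-markers. At each step, the classical state and the scanned symbol select a finite family of operations whose sum is a channel. This family is applied to the register as a measurement, and the outcome determines the next classical state and a head move in $\{-1,0,1\}$. The machine halts on entering its accepting or rejecting state. We place no restriction on its amplitudes.

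\section{Transfer Operators of Quantum Circuits}\label{sec:transfer}

In \cite{Rem}, a transfer operator describes the behavior of an automaton on one side of a cut in its input. We need the same notion for an arbitrary set of gates. Contracting a circuit along a tree decomposition is the method of Markov and Shi \cite{MS}. What matters here is that every partial contraction is itself an operation, and therefore bounded.

\subsection{Definition and Properties of Transfer Operators}

\begin{definition}
Fix a circuit with vertex set $V$, and an input $x$. For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$. Regard the $b$ edges entering $S$ as free inputs and the edges leaving $S$ as free outputs, and apply the vertices of $S$ in topological order. The resulting operation $\Phi_S$ is the \emph{transfer operator} of $S$. Its matrix has an entry for each labeling $P=(P_{\rm in},P_{\rm out})\in\mathcal P^{\partial S}$, namely
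\[
T_S(P)=\Tr\big(P_{\rm out}\,\Phi_S(P_{\rm in}/2^b)\big).
\]
\end{definition}

\begin{lemma}\label{lem:transfer}
Transfer operators have the following properties.
\begin{enumerate}[(i)]
\item Every entry $T_S(P)$ lies in $[-1,1]$, and the only entry of $T_V$ is $\acc(x)$.
\item If $S$ is the disjoint union of $S_1,\dots,S_k$, then $T_S(P)=\sum_{P'}\prod_{j}T_{S_j}(P,P')$. Here $P'$ ranges over the labelings of the edges that join different parts, and each factor reads the labels on its own boundary.
\item If the operations applied in $S$ are changed so that no entry of $T_S$ moves by more than $\eta$, then the acceptance probability moves by at most $4^{|\partial S|}\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The operator $\Phi_S(P_{\rm in}/2^b)$ is Hermitian and, by \eqref{eq:contract}, has trace norm at most $1$. The operator $P_{\rm out}$ is Hermitian of norm $1$. The second claim is the definition of $\acc$.

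(ii) $T_S$ is the matrix of $\Phi_S$ in the normalized Pauli bases. Composition of maps corresponds to the matrix product, and tensor product to the Kronecker product. This proves the identity when every part is a single vertex. Grouping the factors gives the general case.

(iii) By (ii), $\acc(x)=\sum_{P}T_S(P)T_{V\setminus S}(P)$. Now apply (i) to $V\setminus S$.
\end{proof}

\begin{lemma}\label{lem:tree}
For a circuit of size $s$, treewidth $t$, and arity $r$, there are a rooted binary tree of depth $O(\log s)$ and a partition of $V$ into possibly empty sets $V_\nu$, indexed by its nodes, with the following property. If $S_\nu$ is the union of the sets in the subtree at $\nu$, then $|V_\nu|\leq3t+3$ and $|\partial S_\nu|\leq r(3t+3)$.
\end{lemma}
\begin{proof}
Bodlaender \cite{Bod} proved that a graph with $s$ vertices and treewidth $t$ has a rooted binary tree decomposition of depth $O(\log s)$ and width at most $3t+2$. Assign each vertex to one node whose bag contains it. Consider an edge $uv$ with $u\in S_\nu$ and $v\notin S_\nu$. Some bag contains both endpoints, so one of them occurs both inside and outside the subtree at $\nu$. That endpoint lies in the bag of $\nu$, and at most $r(3t+3)$ edges meet this bag.
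\end{proof}

\subsection{Read-Once Circuits}

The upper bound below is the packing argument of \cite{Rem}, applied at every node of the tree. The quantum circuit in the lower bound implements the automaton of Ambainis and Freivalds \cite{AF}.

\begin{proof}[Proof of Theorem~\ref{thm:readonce}]
Let a read-once circuit of treewidth $t$ compute $f$ with bounded error. Take a node $\nu$ from Lemma~\ref{lem:tree}, and put $b=|\partial S_\nu|=O(t)$. Cut $[-1,1]^{4^b}$ into $(12\cdot4^b)^{4^b}$ cubes of side $4^{-b}/6$. The variables of $S_\nu$ occur nowhere else. By Lemma~\ref{lem:transfer}(iii), two assignments to them that put $T_{S_\nu}$ in the same cube induce the same subfunction of $f$. The subfunctions at $\nu$ can therefore be named by $\ell=2^{O(t)}$ bits.

The subfunction at $\nu$ is determined by the subfunctions at its children and the values of the variables in $V_\nu$. Compute each bit of its name by a formula in these $O(\ell+t)$ bits. The name at the root determines $f(x)$. For constant $t$, this is a read-once Boolean circuit of polynomial size. To decompose it, give $\nu$ a bag containing its own name, the names at its children, and its variables. Then attach a decomposition of each formula at $\nu$, with that bag added to every bag. The width is $O(\ell+t)$.

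For the lower bound, let $q$ be a prime, let $n\geq6q$, and let $f(x)=1$ exactly when $q$ divides the Hamming weight $|x|$. By Hoeffding's inequality and a union bound, there are a power of two $d=O(\log q)$ and integers $k_1,\dots,k_d$ such that $|\frac1d\sum_j\cos(2\pi k_ja/q)|\leq\frac12$ whenever $q\nmid a$. Prepare an index $j$ in uniform superposition, together with a target qubit $|0\rangle$. For each $i$ in turn, rotate the target by $2\pi k_j/q$, controlled on $x_i$. Finally, undo the preparation and test for the all-zero state. The acceptance probability is $1$ if $f(x)=1$ and at most $1/4$ otherwise. Each of these steps decomposes into two-qubit gates \cite{Barenco}. If each $x_i$ is prepared just before its use and discarded just after, only $O(\log d)$ wires are live at any time. The treewidth is thus $O(\log\log q)$.

Now take a read-once Boolean circuit for $f$ of treewidth $t'<q$. Its vertices can be partitioned into $A_1,A_2,B$ so that $|B|\leq t'+1$, no edge joins $A_1$ to $A_2$, and each $A_i$ contains at most $2n/3$ variables \cite[Section 7.6]{Cygan}. Each $A_i$ then contains at least $q$ variables. For $0\leq a<q$, choose an input $w_a$ with $a$ ones in $A_1$, with $q-a$ ones in $A_2$, and with none in $B$. All these inputs are accepted.

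Suppose that $w_a$ and $w_{a'}$ give the same values to the vertices of $B$ and their predecessors. Consider the input that follows $w_a$ on $A_1\cup B$ and $w_{a'}$ on $A_2$. By induction in topological order, it gives $A_1\cup B$ the same values as $w_a$ does, and gives $A_2\cup B$ the same values as $w_{a'}$ does. It is therefore accepted, which forces $a=a'$. Hence $2^{3(t'+1)}\geq q$. In every case, the treewidth is $\Omega(\log q)$.
\end{proof}

\section{Upper Bounds on Boolean Depth}\label{sec:sim}

Lemmas~\ref{lem:transfer} and \ref{lem:tree} express $\acc(x)$ by a shallow arithmetic computation in which all values are bounded. We now show that, for such computations, the costs of depth and precision add.

\subsection{Clipped Circuits and On-Line Arithmetic}

Let $y\boxplus z=\max(-1,\min(1,y+z))$. A \emph{clipped circuit} has Boolean variables and constants from $[-1,1]$ at its leaves, and has gates $y\cdot z$ and $y\boxplus z$. All of its values lie in $[-1,1]$.

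\begin{lemma}\label{lem:sum}
If $y_1,\dots,y_k$ and their sum lie in $[-1,1]$, then a clipped circuit of depth $O(\log k)$ computes the sum from the $y_j$. Any function from a constant number of bits to $[-1,1]$ has a clipped circuit of constant depth.
\end{lemma}
\begin{proof}
Pad with zeros so that $k=2^a$. Compute the average by a tree of gates $\frac12y\boxplus\frac12z$, and then double it $a$ times. No clipping occurs. For the second claim, sum over all assignments the desired value times the product of the corresponding literals.
\end{proof}

A \emph{stream} is a sequence $y_1,y_2,\ldots\in\{-1,0,1\}$. It represents $y=\sum_jy_j2^{-j}$, and we write $y^{(j)}$ for the sum of the first $j$ terms. Every number in $[-1,1]$ has a stream. A \emph{cell} is a function of at most eight arguments, with each argument and the value ranging over a set of at most $100$ elements. A stream depending on $x$ has \emph{delay} $\lambda$ if, for every $j$, its $j$th digit is computed from $x$ by a network of cells of depth at most $\lambda+j$.

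The next lemma is a form of on-line arithmetic \cite{TE}. We give a full proof, since we need clipping and an exact account of the depth.

\begin{lemma}\label{lem:online}
If $y$ and $z$ have streams of delay $\lambda$, then $yz$ and $y\boxplus z$ have streams of delay $\lambda+7$.
\end{lemma}
\begin{proof}
We first write $\alpha=y+z$, or $\alpha=yz$, as $\sum_{j\geq1}a_j2^{-j}$, where each $a_j$ is an integer with $|a_j|\leq7$ that is computed in depth $\lambda+j+1$. For the sum, take $a_j=y_j+z_j$.

For the product, note that
\[
y^{(j)}z^{(j)}-y^{(j-1)}z^{(j-1)}=2^{-j}\sum_{i\geq1}u_{j,i}2^{-i},
\qquad u_{j,i}=y_jz_i\,[i\leq j]+z_jy_i\,[i<j],
\]
where brackets denote indicators. Put $\rho_{0,i}=0$, and for $j,i\geq1$ define
\[
\mu_{j,i}=\rho_{j-1,i+1}+u_{j,i},\qquad
\rho_{j,i}=(\mu_{j,i}\bmod2)+\lfloor\mu_{j,i+1}/2\rfloor,\qquad
a_j=\rho_{j-1,1}+\lfloor\mu_{j,1}/2\rfloor .
\]
By induction, $|\mu_{j,i}|\leq6$, $|\rho_{j,i}|\leq4$, and $|a_j|\leq7$. The recurrence only shifts digits and moves carries by one place. Thus, again by induction,
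\[
y^{(j)}z^{(j)}=\sum_{i\leq j}a_i2^{-i}+2^{-j}\sum_{i\geq1}\rho_{j,i}2^{-i}.
\]
Letting $j\to\infty$ gives $yz=\sum_ja_j2^{-j}$. Each $\rho_{j,i}$, and also $a_j$, depends on two of the values $\rho_{j-1,\cdot}$ and on at most six digits of index at most $j$. So each is a single cell, at depth at most $\lambda+j+1$.

It remains to produce a stream $w$ for $\alpha$ clipped to $[-1,1]$. Let $\alpha^{(j)}=\sum_{i\leq j}a_i2^{-i}$, and define recursively
\[
e_j=2^j\big(\alpha^{(j+4)}-w^{(j-1)}\big),\qquad
w_j=\begin{cases}1,&e_j\geq1/2,\\-1,&e_j\leq-1/2,\\0,&\text{otherwise.}\end{cases}
\]
The remainder $E_j=2^j(\alpha-w^{(j)})$ satisfies $E_0=\alpha$, $E_j=2E_{j-1}-w_j$, and $|2E_{j-1}-e_j|\leq7/16$. So a nonzero $w_j$ has the same sign as $E_{j-1}$, while $w_j=0$ implies $|E_j|<1$. Hence $|E_{j-1}|\leq1$ implies $|E_j|\leq1$, and $w$ represents $\alpha$ whenever $|\alpha|\leq1$. If instead $E_{j-1}>1$, then $w_j=1$ and $E_j>1$. So $w$ represents $1$ when $\alpha>1$, and by symmetry it represents $-1$ when $\alpha<-1$.

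Finally, $e_1$ is a multiple of $1/16$, and $e_{j+1}=2(e_j-w_j)+a_{j+5}/16$. If $e_j\geq3$ then $e_{j+1}>3$, and symmetrically for $e_j\leq-3$. Let $\widehat e_j$ be $e_j$ clipped to $[-3,3]$, which takes at most $97$ values. Then $\widehat e_1$ is determined by $a_1,\dots,a_5$, and $\widehat e_{j+1}$ is determined by $\widehat e_j$ and $a_{j+5}$. Thus $\widehat e_j$ has depth at most $\lambda+j+6$, and it determines $w_j$.
\end{proof}

\begin{proposition}\label{prop:pipeline}
For every clipped circuit of depth $d$ and every $p\geq1$, a Boolean circuit of depth $O(d+p)$ computes $p$ signed digits that represent its value to within $2^{-p}$.
\end{proposition}
\begin{proof}
Constants have streams of delay $0$, and so does a variable $x_i$, namely $(x_i,x_i,\dots)$. By Lemma~\ref{lem:online}, the output has a stream of delay $7d$. Each cell has constant Boolean depth.
\end{proof}

\subsection{Simulation of Quantum Formulas and Bounded-Treewidth Circuits}

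\begin{proof}[Proof of Theorem~\ref{thm:main}]
We build a clipped circuit that computes all entries of $T_{S_\nu}$, for each node $\nu$ of the tree in Lemma~\ref{lem:tree}. The entries for a single vertex depend on at most one input bit. The set $S_\nu$ is the disjoint union of the sets at its children and at most $3t+3$ single vertices, and $O(rt)$ edges join different parts. By Lemma~\ref{lem:transfer}(ii), each entry of $T_{S_\nu}$ is therefore a sum of $2^{O(rt)}$ products, each of $O(t)$ entries belonging to the parts.

By Lemma~\ref{lem:transfer}(i), each product lies in $[-1,1]$, and so does the sum. Lemma~\ref{lem:sum} then computes the entry in additional depth $O(rt)$. At the root we obtain $\acc(x)$, in depth $O(rt\log s)$. Apply Proposition~\ref{prop:pipeline} with $p=\lceil\log_2(1/\gamma)\rceil+1$, and compare the result with the threshold by a table lookup.
\end{proof}

\begin{remark}
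The proof approximates $\acc(x)$ on every input, so it also applies to partial functions. It shows, too, that a polynomial-size quantum formula with inverse-polynomial gap can be replaced by an exact quantum formula of polynomial size and logarithmic depth.
\end{remark}

\section{A Separation between Quantum and Boolean Formulas}\label{sec:sep}

No single gate can reveal its low-order bits, since a small change to one gate has a small effect on $\acc(x)$. We show that many gates can reveal them together.

\subsection{Storing Many Bits in Each Angle}

The following matrix is modeled on the coin-weighing matrices of Lindstr\"om \cite{Lin}, in the Fourier form used by Bshouty \cite{Bsh}. It allows $M$ real numbers to control $\Omega(M\log M)$ phases.

\begin{lemma}\label{lem:weigh}
For each $m\geq1$, there is a matrix $G$ with entries in $\{-1,0,1\}$, with $2^m$ columns and at least $m2^m/8$ rows, that has the following property. For every real vector $\tau$ indexed by the rows, there is a real vector $\phi$ such that each coordinate of $G\phi-\tau$ is within $1/32$ of an integer.
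\end{lemma}
\begin{proof}
Index the columns by sets $u\subseteq[m]$, and write $\chi_A(u)=(-1)^{|A\cap u|}$. Index the rows by pairs $(A,j)$, where $A\subseteq[m]$ and $0\leq j\leq|A|/4$. There are at least $\sum_A|A|/4=m2^m/8$ rows. For the row $(A,j)$, let $U$ consist of the $4j$ smallest elements of $A$, and set
\[
G_{(A,j),u}=\chi_{A\setminus U}(u)\,[u\cap U=\emptyset]=16^{-j}\sum_{U'\subseteq U}\chi_{(A\setminus U)\cup U'}(u).
\]
The Fourier coefficients $\widehat\phi(A)=\sum_u\phi_u\chi_A(u)$ may be prescribed freely. The coordinate $(G\phi)_{(A,j)}$ equals $16^{-j}\widehat\phi(A)$ plus a combination of coefficients $\widehat\phi(A')$ with $A'\subsetneq A$.

We choose the coefficients in order of increasing $|A|$. When we reach $A$, we need a real number $\xi=\widehat\phi(A)$ for which $16^{-j}\xi$ is within $1/32$ of a given number $c_j$ modulo $1$, for every $j\leq|A|/4$. Start with $\xi=c_0$. For $j=1,2,\dots$, add to $\xi$ an integer multiple of $16^{j-1}$ that brings $16^{-j}\xi$ within $1/32$ of $c_j$ modulo $1$. This leaves $16^{-i}\xi$ unchanged modulo $1$ for every $i<j$.
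\end{proof}

\subsection{The Formula Size of Almost All Functions}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Write $x=(y,z)$, where $z$ has $k=\lfloor n/2\rfloor$ bits. Let $m$ be least with $m2^m/8\geq2^k$, so that $2^m=O(2^k/n)$. Assign distinct rows of $G$ to the values of $z$, and let $g_u(z)$ be the entry in column $u$. Applying Lemma~\ref{lem:weigh} separately for each $y$, we obtain real functions $\phi_u(y)$ such that
\[
\Theta(y,z)=\sum_u g_u(z)\phi_u(y)
\]
is within $1/32$ of $f(y,z)/4$ modulo $1$, for all $y$ and $z$. Let $R(\theta)$ be the real rotation of a qubit through the angle $2\pi\theta$. Measuring $R(\Theta(y,z))|0\rangle$ gives $f(y,z)$ with probability at least $\cos^2(\pi/16)>2/3$.

Each $g_u$ is the average of two $\pm1$-valued functions. So $R(\Theta)$ is a product of $2^{m+1}$ rotations of the form $R((-1)^{b(z)}\psi(y))$, with $b$ Boolean and $\psi$ real. We implement each of these on one work qubit, using $XR(\theta)X=R(-\theta)$. Write $\psi=\psi_0+(-1)^{y_1}\psi_1$, where $\psi_0$ and $\psi_1$ do not depend on $y_1$. Then
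\[
R(\psi)=R(\psi_0)\,X^{y_1}R(\psi_1)X^{y_1}.
\]
This standard recursion \cite{Mot} implements $R(\psi(y))$ with $O(2^{n-k})$ gates. Each $X^{y_i}$ is a controlled-NOT whose control is a fresh leaf and is then discarded. Next, conjugate by $X^{b(z)}$, computing each of the two controls by its own Boolean formula of size $O(2^k)$. The result is a quantum formula of arity $3$ and total size $O(2^m2^{n-k})=O(2^n/n)$.

For the lower bound on $\QFS$, we repeat Knill's count \cite{Knill} in terms of transfer operators. For $s\geq n$, there are $2^{O(s\log s)}$ ways to choose the graph and the variable labels of a formula of size at most $s$. Cut the range of each gate matrix into $s^{O(1)}$ cubes of side $1/(6\cdot4^rs)$. Suppose that two formulas have the same graph and labels, and that corresponding gates lie in the same cubes. Exchanging the gates one at a time and applying Lemma~\ref{lem:transfer}(iii) shows that their acceptance probabilities differ by at most $1/6$. So only $2^{O(s\log s)}$ functions have $\QFS(f)\leq s$. This is $o(2^{2^n})$ when $s$ is a small constant multiple of $2^n/n$.

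Finally, there are only $n^{O(s)}$ Boolean formulas of size at most $s$. This gives the bound $\FS(f)=\Omega(2^n/\log n)$ of Riordan and Shannon \cite{RS} for almost all $f$.
\end{proof}

\begin{remark}
Only the rotation angles in our formula depend on $f$. Thus a fixed formula with $s$ gates computes $2^{\Omega(s\log s)}$ different functions as its angles vary, and the logarithm in the packing bound cannot be removed. It is essential here that arbitrary one-qubit gates are allowed, as they are in \cite{Yao,RV,CKP}.
\end{remark}

\section{Two-Way Quantum Finite Automata}\label{sec:twoway}

After discounting long computations, the acceptance probability of a 2QCFA is determined by a banded linear system whose condition number $\kappa$ is polynomial in $n$ and $T(n)$. Eliminating variables along a balanced tree, as in nested dissection \cite{George}, may lose $\Theta(\log\kappa)$ digits at each level. We instead begin with a heavily regularized system and halve the regularization repeatedly. Each stage is expressed in coordinates supplied by the previous stage, and in these coordinates every step is well conditioned. The stages can then be overlapped with the levels of the tree.

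\subsection{Eliminating Square Roots}

A \emph{root gate} computes $\sigma(y)=1/(2\sqrt y)$. We permit it only where its argument lies in $[1/4,1]$ on every Boolean input.

\begin{lemma}\label{lem:root}
A clipped circuit of depth $d$ with root gates can be approximated to within $2^{-p}$ by a clipped circuit of depth $O(d+p)$ without them.
\end{lemma}
\begin{proof}
We make a copy $g^j$ of each gate $g$ for each round $j\geq0$. Leaves are unchanged, and an ordinary gate is applied to the round-$j$ copies of its arguments. For a root gate $g$ with argument $h$, put $g^0=1$ and
\[
g^j=g^{j-1}\boxplus\Big(\tfrac18\boxplus\big(-\tfrac12\big)\,h^j\,(g^{j-1})^2\Big).
\]
The inner sum is never clipped. Since $z+\frac18-\frac12yz^2>0$ for $z\in[0,1]$ and $y\leq1$, we always have $g^j\in[0,1]$.

Let $y_*$ and $z_*$ be the true values of $h$ and $g$, so that $y_*z_*^2=1/4$. Then
\[
z+\tfrac18-\tfrac12yz^2-z_*=(z-z_*)\big(1-\tfrac12y_*(z+z_*)\big)-\tfrac12(y-y_*)z^2 .
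\]
For $z\in[0,1]$, the factor multiplying $z-z_*$ lies in $[0,7/8]$, because $y_*z_*\geq1/4$. Clipping does not increase the distance to $z_*$. Writing $\err$ for the distance from the true value, we get
\[
\err(g^j)\leq\tfrac78\err(g^{j-1})+\tfrac12\err(h^j).
\]
At an ordinary gate, the error is at most the sum of the errors of the arguments. All errors are at most $2$, and $\frac78\cdot\frac{16}{15}+\frac1{16}<1$. By induction, $\err(g^j)\leq2\cdot8^{\operatorname{depth}(g)}(15/16)^j$. The copy $g^j$ has depth $O(\operatorname{depth}(g)+j)$, and it suffices to take $j=O(d+p)$.
\end{proof}

\subsection{Banded Linear Systems}

\begin{proposition}\label{prop:band}
Let $A=A(x)$ be a real block-tridiagonal matrix with $m\geq2$ block rows and square blocks of constant size. Suppose that each block row has norm at most $1$ and depends on a constant number of fixed input bits. Suppose also that $\|A^{-1}\|\leq\kappa$ for all $x$, where $\kappa\geq2$. Then, for $0<\epsilon<1$, a Boolean circuit of depth $O(\log(m\kappa/\epsilon))$ approximates the entries of the upper-left block of $A^{-1}$ to within $\epsilon$.
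\end{proposition}
\begin{proof}
\emph{The quadratic forms.} Let $v=(v_1,\dots,v_m)$ be a vector of blocks. The $i$th block of $Av$ depends only on the blocks indexed by $U_i=\{i-1,i,i+1\}\cap[m]$. Define
\[
q_i^0(v)=2\|v_{U_i}\|^2,\qquad q_i^j(v)=\|(Av)_i\|^2+2^{1-j}\|v_{U_i}\|^2\quad(j\geq1).
\]
Then $\frac12q_i^{j-1}\leq q_i^j\leq q_i^{j-1}$ for all $j\geq1$.

Take a balanced binary tree with leaves $1,\dots,m$, and identify each node $g$ with its interval of leaves. Let $J=\{1,2\}$. Let $B_g$ consist of the indices in $\bigcup_{i\in g}U_i$ that also lie in $J$ or in some $U_i$ with $i\notin g$. Thus $|B_g|\leq6$, and $B_g=J$ at the root. Let $Q_g^j$ be the positive definite form in $v_{B_g}$ obtained by minimizing $\sum_{i\in g}q_i^j$ over all other blocks. This form plays the role of the transfer operator of $g$.

Suppose that $g$ has children $a$ and $b$. Put $W_g^j=Q_a^j+Q_b^j$, a form in the blocks indexed by $B_a\cup B_b\supseteq B_g$. A block that is used by one child but is not on that child's boundary is neither used by the other child nor in $B_g$. Hence $Q_g^j$ is obtained from $W_g^j$ by minimizing over the blocks outside $B_g$. Sums and minima preserve inequalities, so, identifying forms with symmetric matrices,
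\begin{equation}\label{eq:ratio}
\tfrac12Q_g^{j-1}\preceq Q_g^j\preceq Q_g^{j-1},\qquad \tfrac12W_g^{j-1}\preceq W_g^j\preceq W_g^{j-1}.
\end{equation}

\emph{The recurrence.} Take the Cholesky factorizations $Q_g^j=(C_g^j)^{\mathsf T}C_g^j$ and $W_g^j=(F_g^j)^{\mathsf T}F_g^j$, whose factors are upper triangular with positive diagonal. For $W_g^j$, we order the coordinates so that those of $B_g$ come last, in their usual order. Then $C_g^j$ is the lower-right block of $F_g^j$. Let $E_g^j$ be the matrix of the map $v\mapsto(C_a^jv_{B_a},C_b^jv_{B_b})$, and define
\[
H_g^j=E_g^j(F_g^j)^{-1},\qquad D_g^j=C_g^j(C_g^{j-1})^{-1}.
\]
Since $(E_g^j)^{\mathsf T}E_g^j=W_g^j$, the columns of $H_g^j$ are orthonormal. By \eqref{eq:ratio}, $\|D_g^j\|\leq1$. The central identity is
\begin{equation}\label{eq:qr}
Y:=\begin{pmatrix}D_a^j&0\\0&D_b^j\end{pmatrix}H_g^{j-1}=E_g^j(F_g^{j-1})^{-1}=H_g^jR,
\qquad\text{where } R=F_g^j(F_g^{j-1})^{-1}.
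\end{equation}
The matrix $R$ is upper triangular with positive diagonal, and its lower-right block is $D_g^j$. So \eqref{eq:qr} is the unique QR factorization of $Y$. By \eqref{eq:ratio}, all singular values of $Y$ lie in $[1/\sqrt2,1]$.

We can therefore recover $H_g^j$ and $D_g^j$ from $Y$ by the Gram--Schmidt process. If $y_l$ and $h_l$ are the columns of $Y$ and $H_g^j$, then
\[
\widetilde y_l=y_l-\sum_{i<l}\langle h_i,y_l\rangle h_i,\qquad
h_l=2\,\sigma\big(\|\widetilde y_l\|^2\big)\,\widetilde y_l,\qquad
R=(H_g^j)^{\mathsf T}Y.
\]
Here $\|\widetilde y_l\|^2\in[1/2,1]$, because $\widetilde y_l$ is the image under $Y$ of a vector with a coordinate equal to $1$, and is also a projection of $y_l$. All the vectors and matrices in this process have constant dimension and norm at most $1$. By Lemma~\ref{lem:sum}, a clipped circuit of constant depth with root gates computes $H_g^j$ and $D_g^j$ from $D_a^j$, $D_b^j$, and $H_g^{j-1}$.

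The matrices $H_g^0$ and $C_g^0$ do not depend on $x$. At a leaf $i$, each $D_i^j$ depends on a constant number of input bits. By induction, $D_g^j$ and $H_g^j$ are computed in depth $O(\operatorname{height}(g)+j)$.

\emph{The output.} Drop the subscript at the root. Each index lies in at most three sets $U_i$, so $Q^j\preceq Q^0\preceq6I$. Thus the matrices $C^j/3=D^j(C^{j-1}/3)$ have norm less than $1$, and they are computed in depth $O(\log m+j)$. By Lemma~\ref{lem:root} and Proposition~\ref{prop:pipeline}, a Boolean circuit of depth $O(\log m+j+p)$ outputs $O(p)$ bits that determine $Q^j$ to within $O(2^{-p})$.

Let $Q$ be the form in $v_J$ obtained by minimizing $\|Av\|^2$ over the other blocks. From $\|v\|\leq\kappa\|Av\|$ we get
\[
\kappa^{-2}I\preceq Q\preceq Q^j\preceq(1+6\kappa^22^{-j})\,Q .
\]
So these bits determine $Q$ to within $O(2^{-p}+\kappa^22^{-j})$, and they determine $Q^{-1}$ to within $O(\kappa^42^{-p}+\kappa^62^{-j})$.

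By the Schur complement formula, $Q^{-1}$ is the $J\times J$ submatrix of $(A^{\mathsf T}A)^{-1}$. We have $A^{-1}=(A^{\mathsf T}A)^{-1}A^{\mathsf T}$, and the first block row of $A$ is supported on $J$. Hence $Q^{-1}$ and that block row determine the upper-left block of $A^{-1}$.

Choose $p$ and $j$ to be sufficiently large multiples of $\log(\kappa/\epsilon)$. Then any two inputs that yield the same $O(p)$ bits and the same first block row have answers within $\epsilon/2$ of each other. A table lookup outputs the rounded answer for one such input.
\end{proof}

\subsection{The Depth of 2QCFA Languages}

\begin{proof}[Proof of Theorem~\ref{thm:twoway}]
Let the automaton have error at most $\frac12-\delta$, where $\delta>0$. Modify it so that it walks to the left end-marker before accepting. Its expected time on inputs of length $n$ is then at most $T'=T(n)+n+2$. Encode each input symbol by a constant number of bits, reading unused codes as some fixed symbol.

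Number the tape positions $1,\dots,m$, where $m=n+2$. Describe the branches that have not yet halted by a real vector $v=(v_1,\dots,v_m)$. The block $v_i$ lists, for each non-halting classical state, the unnormalized density operator of the branches that are in that state at position $i$. We use an orthonormal basis of the Hermitian operators, so the blocks have a constant size $k$. Let $\|v\|_1$ be the sum of the trace norms of all these operators. Then $\|v\|\leq\|v\|_1\leq\sqrt{km}\,\|v\|$.

One step of the automaton acts by a block-tridiagonal matrix $M$. Each block row of $M$ depends on at most three tape symbols and has norm bounded by a constant. By \eqref{eq:contract}, $\|Mv\|_1\leq\|v\|_1$. The initial vector $v^0$ is supported on the first block. The probability of accepting at step $j+1$ is $\alpha(M^jv^0)$, where $\alpha$ is a fixed linear functional of the first block.

Put $\lambda=1-\delta/(4T')$. Since $1-\lambda^j\leq(1-\lambda)j$, the number
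\[
\sum_{j\geq0}\lambda^j\alpha(M^jv^0)=\alpha\big((I-\lambda M)^{-1}v^0\big)
\]
differs from the acceptance probability by at most $(1-\lambda)T'=\delta/4$. It is a fixed linear function of the upper-left block of $(I-\lambda M)^{-1}$. Moreover, on every input,
\[
\|(I-\lambda M)^{-1}\|\leq\frac{\sqrt{km}}{1-\lambda}=(nT(n))^{O(1)}.
\]
Divide $I-\lambda M$ by a constant so that its block rows have norm at most $1$, and apply Proposition~\ref{prop:band} with a small constant $\epsilon$. A final table lookup decides membership.
\end{proof}

\section{Discussion}\label{sec:disc}

Quantum formulas are asymptotically smaller than Boolean formulas for almost all functions, yet they are never more than polynomially smaller. Both facts concern the $\Theta(\log s)$ bits needed to specify a transfer operator. A quantum formula can use all of these bits, but a Boolean circuit can process them with only an additive cost in depth. The same cost covers constant treewidth and, after a second round of pipelining, the feedback of a two-way head.

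We have not tried to optimize the exponent in Corollary~\ref{cor:main}. The ratio $\FS(f)/\QFS(f)$ given by Theorem~\ref{thm:sep} is only about $\log s/\log\log s$, where $s=\QFS(f)$. A wide interval remains between the two results.

\begin{openProb}
Are there a constant $c>1$ and a family of functions, with $\QFS(f)\to\infty$, for which $\FS(f)\geq\QFS(f)^{c}$?
\end{openProb}

Our simulations pay for precision linearly in depth. They give nothing useful for exponentially small gaps or for exponential running times.

\begin{openProb}
Can polynomial-size quantum formulas with unbounded error be simulated in $\NC$? Is every language recognized with bounded error by a 2QCFA in expected exponential time in $\NC$?
\end{openProb}

\end{document}
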